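\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\cn}{\check{\mathfrak n}}
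\newcommand{\cN}{\check N}
\newcommand{\ca}{\check\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde e}
\newcommand{\tf}{\tilde f}
\newcommand{\tm}{\tilde m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Mirkovi\'c--Vilonen cycles for Kac--Moody algebras]{Mirkovi\'c--Vilonen cycles for Kac--Moody algebras:\\ Central fibers, crystals and the dual unipotent group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study central fibers in spaces of based maps from $\PP^1$ to the thick flag variety of a symmetrizable Kac--Moody algebra. They take the place of intersections of attracting and repelling sets in the affine Grassmannian. We prove the conjecture of Braverman, Finkelberg and Gaitsgory that these fibers have the expected dimension, and we show that their irreducible components form the crystal $B(\infty)$ of the Langlands dual algebra. Both statements had been established in finite and affine type. Specialization of cycles turns the span of the components into a commutative algebra, which we identify with the coordinate ring of the dual unipotent group. This gives a Mirkovi\'c--Vilonen basis in every symmetrizable type. All computations reduce, by a base change map, to $2\times2$ matrices of power series. As an application we realize integrable highest weight modules and tensor product multiplicities by cycles.
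\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}
A regular dominant cocharacter of a semisimple group defines a $\Gm$-action on its affine Grassmannian. The intersections of the attracting sets with the repelling sets encode the positive part $\cn$ of the Langlands dual Lie algebra in three increasingly precise ways. They are equidimensional \cite{MV}. Their irreducible components, the stable Mirkovi\'c--Vilonen cycles, form the crystal $B(\infty)$ \cite{BG}, \cite{BFG}. Finally, these cycles give a basis of the algebra $\C[\cN]$, whose structure constants are intersection multiplicities \cite{BKK}. Closely related descriptions of $U(\cn)$ appear in \cite{FFKM}, \cite{Sch}, \cite{FKM}.

For a Kac--Moody group the affine Grassmannian is not an ind-scheme of ind-finite type, and the usual arguments break down. Braverman, Finkelberg and Gaitsgory \cite{BFG} observed that the intersections themselves survive. They are the \emph{central fibers} $F^\mu$ of spaces of based maps to Kashiwara's flag scheme, and they have finite type. The authors of \cite{BFG} conjectured that $F^\mu$ always has the expected dimension. Assuming this they constructed a crystal on the components, and assuming a second conjecture they identified it with $B(\infty)$. They verified both conjectures in finite and affine type. The affine proof uses Uhlenbeck spaces of bundles on a surface, which have no counterpart in indefinite type.

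Much more is now known in affine type: see Muthiah \cite{Mut} for the crystal, Nakajima \cite{Nak} for Coulomb branches of affine type $A$, and Bouthier--Vasserot \cite{BV} for a geometric Satake equivalence. In general type the closest work is that of Gaussent and Rousseau \cite{GR}, see also \cite{Heb}. Using masures, they cut set-theoretic analogues of the intersections into pieces indexed by paths. The number of parameters of a piece is at most the expected one, with equality for Lakshmibai--Seshadri paths. This gives the expected dimensions and counts on the level of sets, and a comparison with $F^\mu$ may well give another proof of our first theorem. It does not describe how cycles degenerate, and we know of no earlier construction of the algebra, or of the basis, in indefinite type.

\section*{Main results}
Let $\fg$ be a symmetrizable Kac--Moody algebra over $\C$ with thick flag variety $\cX$. Let $\mu=\sum\mu_i\ca_i$ be a non-negative combination of simple coroots and put $|\mu|=\sum\mu_i$. The space $Z^\mu$ of based maps $\PP^1\to\cX$ of degree $\mu$ is smooth of dimension $2|\mu|$. Pulling back the Schubert divisors gives a morphism
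$$\pi\colon Z^\mu\to\A^\mu=\textstyle\prod_i\Sym^{\mu_i}\A^1,$$
and $F^\mu=\pi^{-1}(\mu\cdot0)$.

\subsection{Central fibers}
We first prove the dimension conjecture of \cite{BFG}.

\begin{theorem*}[Theorem \ref{thm:flat}]
The morphism $\pi$ is flat, and $F^\mu$ has pure dimension $|\mu|$.
\end{theorem*}

\subsection{Crystals}
Orders of vanishing of generalized minors define two families of functions $\eps_i,\eps_i^*$ on irreducible components. They come from two crystal structures, which we construct directly.

\begin{theorem*}[Theorems \ref{thm:crystal} and \ref{thm:flat}]
The set $\bigsqcup_\mu\Irr F^\mu$ is the crystal $B(\infty)$ of the Langlands dual algebra $\cg$. Kashiwara's involution exchanges the two crystal structures.
\end{theorem*}

\subsection{The specialization algebra}
Let $V=\bigoplus_\mu H^{BM}_{2|\mu|}(F^\mu,\C)$. There is a family over $\A^1$ with general fiber $F^\mu\times F^\nu$ and special fiber $F^{\mu+\nu}$. Specialization along it defines a product on $V$, whose structure constants in the basis of components are non-negative integers. Our main result is the following.

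\begin{theorem*}[Theorem \ref{thm:main}]
There is a canonical isomorphism of graded algebras $V\cong\C[\cN]$, under which the components form a biperfect basis. Dually,
$$\textstyle\bigoplus_\mu H^{2|\mu|}_c(F^\mu,\C)\cong U(\cn),$$
and cospecialization corresponds to the coproduct.
\end{theorem*}

\subsection{Integrable modules}
For a dominant integral weight $\lambda$ of $\cg$, bounds on the order of one pole for each simple root cut out a closed subvariety $F^\mu_\lambda\subset F^\mu$.

\begin{corollary*}[Corollary \ref{cor:modules}]
There is an isomorphism $H^{BM}_{2|\mu|}(F^\mu_\lambda,\C)\cong L(\lambda)_{\lambda-\mu}$. The multiplicity of $L(\lambda+\lambda'-\mu)$ in $L(\lambda)\otimes L(\lambda')$ is the number of components of $F^\mu$ with $\eps_i\leq\lambda_i$ and $\eps_i^*\leq\lambda_i'$ for all $i$.
\end{corollary*}

\subsection{Method}
The specialization algebra is partly motivated by the treatment of open Richardson varieties by Eberhardt and Stroppel \cite{ES}. They assemble the compactly supported cohomology of all intersections of attractors and repellers into one algebra, using cospecialization in a family over $\A^1$. They compute with it by means of explicit product decompositions and of a base change map to a small group of matrices.

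Our argument has analogues of these three ingredients, though it uses no theorem of \cite{ES}. Our family is the factorization family instead of the Drinfeld--Gaitsgory interpolation, so on cohomology it yields a coproduct. The product decomposition is Lemma \ref{lem:mult}, and the base change map is a $2\times2$ matrix of generalized minors.

The step that removes the restriction to affine type is to pass from maps to arcs. On arcs all root subgroups $\SL_2$ act from both sides, and no component can be stable under all of them. We therefore need no compactification of $Z^\mu$. Comparing arcs with global maps is a familiar device, see \cite{BNS}. So is building crystals from strings of irreducible components, see \cite{KSa}, \cite{BG}, \cite{BFG}.

\subsection{Future work}
We do not construct a category of perverse sheaves. We also do not prove the Satake conjecture of \cite{BFN}, which is phrased in terms of attracting sets in Coulomb branches. A natural next step is to compare those sets with $F^\mu_\lambda$.

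\setcounter{tocdepth}{1}
\tableofcontents

\addtocontents{toc}{\protect\medskip}
\addcontentsline{toc}{section}{Part I: Arcs and crystals}
\section{Thick flag varieties and contact loci}

\subsection{Notations}\label{sec:notations}
Let $(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix, with $I$ finite and $a_{ij}=\langle\ca_i,\alpha_j\rangle$. The dual algebra $\cg$ has simple roots $\ca_i$. Its positive part $\cn$ is generated by elements $e_i$ subject to $(\ad e_i)^{1-a_{ji}}e_j=0$ for $i\neq j$, see \cite[Theorem 9.11]{Kac}. By $\C[\cN]$ we mean the graded dual of the Hopf algebra $U(\cn)$. Put $Q_+=\sum_i\Z_{\geq0}\ca_i$.

Let $T$ be a maximal torus for $\fg$ whose character lattice contains fundamental weights $\Lambda_i$. Let $N$ and $N^-$ be the completed unipotent groups, and let $B=TN$. We use the following properties of Kashiwara's scheme $\GG$, see \cite{Kas} and also \cite{KSh}.
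\begin{enumerate}[(G-1)]
\item The scheme $\GG$ carries a left action of each negative minimal parabolic group and a commuting right action of each positive one. In particular the subgroup $\SL_2^{(i)}$ acts on both sides. The map $\GG\to\cX=\GG/B$ is a Zariski locally trivial torsor.
\item Matrix coefficients of integrable highest weight modules are regular functions on $\GG$. We write $\Delta_i$ for the highest matrix coefficient of $L(\Lambda_i)$.
\item\label{G3} The locus $\GG_0$ where all $\Delta_i$ are non-zero is the big cell $N^-\times T\times N$. Its left translates $\dot w\GG_0$ by the Weyl group cover $\GG$.
\item\label{G4} The scheme $\cX$ is an increasing union of $N^-$-stable open subschemes $\cX'$. Each $\cX'$ is a torsor, under a normal subgroup of $N^-$ of finite codimension, over a smooth scheme of finite type.
\end{enumerate}
For finite-dimensional $\fg$, the scheme $\GG$ is just the group.

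\subsection{Base change}
Fix $i\in I$. The two highest weight spaces of $L(\Lambda_i)$, of weights $\Lambda_i$ and $\Lambda_i-\alpha_i$, span the standard representation of $\SL_2^{(i)}$. The four corresponding matrix coefficients define the \emph{base change map}
$$m=m^{(i)}=\begin{pmatrix}m_{11}&m_{12}\\ m_{21}&m_{22}\end{pmatrix}\colon\GG\to\Mat_2,\qquad m_{11}=\Delta_i.$$
For $h,h'\in\SL_2^{(i)}$ we have
\begin{equation}\label{eq:equiv}
m(hgh')=h\,m(g)\,h',\qquad m^{(j)}_{a1}(gh')=m^{(j)}_{a1}(g),\qquad m^{(j)}_{1a}(hg)=m^{(j)}_{1a}(g)
\end{equation}
for $j\neq i$ and $a=1,2$. The last two identities hold because $\SL_2^{(i)}$ fixes the highest weight vector of $L(\Lambda_j)$ and its dual. The group $N^-$ multiplies $m$ on the left by lower unitriangular matrices, and $B$ multiplies it on the right by upper triangular matrices.

We also need the identity of Fomin and Zelevinsky \cite{FZ},
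\begin{equation}\label{eq:det}
\det m=\eta\prod_{j\neq i}\Delta_j^{-a_{ji}},
\end{equation}
where $\eta$ is invertible on $\GG$. Indeed, $\det m$ is invariant under $N^-\times N$ and restricts to the character $2\Lambda_i-\alpha_i$ on $T$. This character differs from $-\sum_{j\neq i}a_{ji}\Lambda_j$ by one which is trivial on all coroots, that is, by the weight of a one-dimensional module.

\subsection{Contact loci}
Let $\cO=\C[[t]]$ and let $\cJ$ be the arc scheme of $\GG$, so that $\cJ(\C)=\GG(\cO)$. By \ref{G3} it is irreducible and covered by open subschemes $T\times\A^\infty$. In such a chart, a prime ideal of finite height is generated by polynomials in finitely many variables, and the localization at it is a regular Noetherian ring. Irreducible closed subsets of finite codimension therefore obey the usual dimension theory. We give them the reduced structure.

Let $C\subset\cJ$ be irreducible and closed, and let $\phi$ be a function on $\GG$. We write $\ord_C\phi$ for the $t$-adic order of $\phi$ along the generic arc of $C$. It is a lower bound for the order along every arc in $C$. For a tuple of functions we take the minimum.

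\begin{definition}
For $\mu\in Q_+$ the \emph{contact locus} $\cC_\mu\subset\cJ$ consists of the arcs along which $\Delta_i$ has order at least $\mu_i$ for every $i$. We write $\fB(\mu)$ for its set of irreducible components.
\end{definition}

The locus $\cC_\mu$ is cut out by $|\mu|$ equations, so its components have codimension at most $|\mu|$. We put $\Gamma_i=\SL_2^{(i)}(\cO)$ and use the following remark repeatedly.

\begin{remark}\label{rem:stable}
Let $C\in\fB(\mu)$, and let $\Gamma$ be a connected group scheme acting on $\cJ$ with $\Gamma C\subset\cC_\mu$. Then $\Gamma C=C$, because $\Gamma C$ is irreducible and contains $C$. In particular $C$ is stable under $N^-(\cO)$ on the left and under $B(\cO)$ on the right.
\end{remark}

\section{Contact loci: Strings and codimension}

\subsection{An illustrative example}
Let $\GG=\SL_2$ and $k>0$. On $\cC_{k\ca}$ the entry $m_{11}$ is divisible by $t^k$, so $m_{21}$ is a unit. Sweeping $\cC_{k\ca}$ by $\SL_2(\cO)$ gives all of $\cJ$. We get $\cC_{k\ca}$ back by asking the first $k$ coefficients of $x=m_{11}/m_{21}$ to vanish. In general every component arises from a smaller weight in exactly this way.

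\subsection{Formal definitions and results}
Fix $i\in I$. Let $D\subset\cJ$ be irreducible, closed, of finite codimension and stable under the left action of $\Gamma_i$. Assume that $c=\ord_D(m_{11},m_{21})$ is finite. Let $D^\circ\subset D$ be the open subset where $m_{21}$ has order exactly $c$. It is non-empty, since $\Gamma_i$ can exchange the rows of $m$ up to sign. Let $D^0\subset D^\circ$ be the locus where $m_{11}=0$.

\begin{lemma}[Multiplicative structure]\label{lem:mult}
The map
$$\psi\colon\cO\times D^0\to D^\circ,\qquad(x,\gamma)\mapsto\begin{pmatrix}1&x\\0&1\end{pmatrix}\gamma,$$
is an isomorphism. For $k\geq0$, the closure $D[k]$ of $\psi(t^k\cO\times D^0)$ is irreducible of codimension $\codim D+k$. It satisfies $\ord_{D[k]}m_{21}=c$ and $\ord_{D[k]}m_{11}=c+k$, and $\Gamma_iD[k]$ is dense in $D$.
\end{lemma}
\begin{proof}
On $D$ both $m_{11}$ and $m_{21}$ are divisible by $t^c$. Hence $x=m_{11}/m_{21}$ is a morphism $D^\circ\to\cO$. By \eqref{eq:equiv} the upper unitriangular subgroup of $\Gamma_i$ preserves $D^\circ$ and translates $x$. So $\psi$ is an isomorphism, and $D^0$ is integral. The other statements follow from the product decomposition.
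\end{proof}

\begin{lemma}[No stable components]\label{lem:head}
Let $C\in\fB(\mu)$.
\begin{enumerate}[(a)]
\item If $\ord_Cm^{(i)}_{21}\geq\mu_i$, then $\Gamma_iC=C$.
\item If $\mu\neq0$, then $\ord_Cm^{(i)}_{21}<\mu_i$ for some $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the first column of $m^{(i)}$ is divisible by $t^{\mu_i}$ on $C$. By \eqref{eq:equiv} we get $\Gamma_iC\subset\cC_\mu$, and Remark \ref{rem:stable} applies.

Suppose that the conclusion of (b) fails. Then $C$ is stable under every $\Gamma_i$, hence under every $\dot w$. By \ref{G3} it contains an arc centered in $\GG_0$. All $\Delta_i$ have order zero along this arc, so $\mu=0$.
\end{proof}

\begin{theorem}[Codimension]\label{thm:codim}
Every $C\in\fB(\mu)$ has codimension $|\mu|$, and $\ord_C\Delta_i=\mu_i$ for all $i$.
\end{theorem}
\begin{proof}
We prove the first claim by induction on $|\mu|$, the case $\mu=0$ being clear. Let $\mu\neq0$. Choose $i$ with $c=\ord_Cm_{21}<\mu_i$, and put $k=\mu_i-c$. Let $D$ be the closure of $\Gamma_iC$. It is irreducible and $\Gamma_i$-stable, and $\ord_D(m_{11},m_{21})=c$. It lies in $\cC_{\mu-k\ca_i}$, so $\codim D\geq|\mu|-k$ by induction. The generic point of $C$ lies in $D^\circ$ and has $x\in t^k\cO$. Thus $C\subset D[k]$, and
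$$\codim C\geq\codim D+k\geq|\mu|.$$
We noted the opposite inequality above. For the second claim, $C$ cannot lie in $\cC_{\mu+\ca_i}$, all of whose components have larger codimension.
\end{proof}

\begin{remark}
In the language of \cite{ELM}, the theorem says that $\cX$ together with the sum of its Schubert divisors is a log canonical pair. Compare the results of Kumar and Schwede \cite{KuS} for Richardson varieties.
\end{remark}

By Theorem \ref{thm:codim} the sets $\fB(\mu)$ are disjoint. Let $\fB$ be their union. For $C\in\fB(\mu)$ put
$$\wt C=-\mu,\qquad\eps_i(C)=\mu_i-\ord_C(m_{11},m_{21}),\qquad\eps_i^*(C)=\mu_i-\ord_C(m_{11},m_{12}).$$
Then $\eps_i(C)=0$ if and only if $\Gamma_iC=C$.

\begin{proposition}[Strings]\label{prop:strings}
The map $C\mapsto(\overline{\Gamma_iC},\eps_i(C))$ is a bijection
$$\fB\to\{D\in\fB\mid\eps_i(D)=0\}\times\Z_{\geq0}$$
with inverse $(D,k)\mapsto D[k]$. We have $\wt D[k]=\wt D-k\ca_i$.
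\end{proposition}
\begin{proof}
Let $C\in\fB(\mu)$ and $k=\eps_i(C)$. If $k=0$, then $C=C[0]$. Otherwise all inequalities in the proof of Theorem \ref{thm:codim} are equalities. Hence $D=\overline{\Gamma_iC}$ lies in $\fB(\mu-k\ca_i)$ and $C=D[k]$.

Conversely, let $D\in\fB(\nu)$ be $\Gamma_i$-stable. Then $D[k]$ lies in $\cC_{\nu+k\ca_i}$ and has codimension $|\nu|+k$, so it is a component. Lemma \ref{lem:mult} recovers $D$ and $k$ from it.
\end{proof}

Define $\tf_iD[k]=D[k+1]$. Define $\te_iD[k]=D[k-1]$ for $k>0$, and $\te_iD=0$. Together with $\wt$ and $\eps_i$, these operators make $\fB$ a crystal for $\cg$.

Lemma \ref{lem:mult} and Proposition \ref{prop:strings} hold, with the same proofs, for the right action of $\Gamma_i$. One exchanges rows and columns, and uses $x=m_{11}/m_{12}$. This gives a second crystal structure $(\eps_i^*,\te_i^*,\tf_i^*)$ on $\fB$.

\section{The crystal of components}

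\subsection{Comparing left and right strings}

\begin{lemma}[Two colours]\label{lem:two}
Let $i\neq j$. Then $\tf_i$ preserves $\eps_j^*$, the operator $\tf_j^*$ preserves $\eps_i$, and $\tf_i\tf_j^*=\tf_j^*\tf_i$.
\end{lemma}
\begin{proof}
By \eqref{eq:equiv} the first row of $m^{(j)}$ is invariant under the left action of $\Gamma_i$. So $\eps_j^*(C)$ depends only on $\overline{\Gamma_iC}$. Likewise $\eps_i(C)$ depends only on $\overline{C\Gamma_j}$. Applying Proposition \ref{prop:strings} once on each side, we see that $C$ is determined by the triple $(\overline{\Gamma_iC\Gamma_j},\eps_i(C),\eps_j^*(C))$. The operator $\tf_i$ adds one to the second entry, and $\tf_j^*$ adds one to the third.
\end{proof}

Now fix $i$. To $C\in\fB(\mu)$ we attach
$$C_0=\overline{\Gamma_iC\Gamma_i},\qquad c=\ord_C(m),\qquad k=\mu_i-c,\qquad n=\ord_C(\det m)-2c.$$
By Proposition \ref{prop:strings}, $C_0$ lies in $\fB$. The numbers $c$ and $n\geq0$ depend only on $C_0$. Both $\tf_i$ and $\tf_i^*$ preserve $C_0$ and add one to $k$. By \eqref{eq:det},
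\begin{equation}\label{eq:weight}
\langle\wt C,\alpha_i\rangle=n-2k.
\end{equation}

\begin{lemma}[One colour]\label{lem:one}
With this notation the following hold.
\begin{enumerate}[(a)]
\item $\eps_i(C)+\eps_i^*(C)=\max(k,2k-n)$.
\item $C$ is determined by $C_0$, $k$ and $\eps_i(C)$.
\item If $\eps_i^*(C)=0$, then $\eps_i(C)=k\leq n$ and $\te_i^kC=C_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $C=D[a]$ with $a=\eps_i(C)$, and put $l=k-a$ and $\tm=t^{-c}m$. On $D$ the first column of $\tm$ is divisible by $t^l$, so $0\leq l\leq n$.

The entry $\tm_{22}$ is a unit at the generic point of $D$. Indeed, $\tm$ is generically non-zero modulo $t$. By Remark \ref{rem:stable}, $D$ is stable under adding multiples of the first row to the second, and of the first column to the second. So if $\tm_{22}$ vanished modulo $t$ on $D$, all four entries would.

On $D^\circ\cong\cO\times D^0$ the entry $\tm_{21}$ has order $l$, and
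$$\tm_{11}=x\,\tm_{21},\qquad\tm_{12}=x\,\tm_{22}-\frac{\det\tm}{\tm_{21}}.$$
The second row and the determinant are functions on $D^0$ alone. At the generic point of $C$, the series $x$ is a generic element of $t^a\cO$, independent of $D^0$. Hence $\ord_C\tm_{12}=\min(a,n-l)$. This is at most $k$, so
\begin{equation}\label{eq:epsstar}
\eps_i^*(C)=k-\min(a,n-l).
\end{equation}
Adding $a$ gives (a). Formula \eqref{eq:epsstar} applied to $D$ gives $\eps_i^*(D)=l$. Therefore $C=\tf_i^a(\tf_i^*)^lC_0$, which proves (b). If \eqref{eq:epsstar} vanishes, then $l=0$ and $a\leq n$, which proves (c).
\end{proof}

\begin{corollary}\label{cor:head}
If $C\in\fB$ has $\eps_i(C)=0$ for all $i$, or $\eps_i^*(C)=0$ for all $i$, then $C=\cJ$.
\end{corollary}
\begin{proof}
The first case is Lemma \ref{lem:head}. For the second, take a counterexample $C$ with $|\mu|$ minimal, and choose $i$ with $a=\eps_i(C)>0$. By Lemmas \ref{lem:two} and \ref{lem:one}(c), all $\eps_j^*$ vanish on $\te_i^aC=C_0$. By minimality $C_0=\cJ$. Then $n=0$, contradicting $a\leq n$.
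\end{proof}

\subsection{Identification with $B(\infty)$}
We use the criterion of Kashiwara and Saito \cite[Proposition 3.2.3]{KSa}, in the form given in \cite[Proposition 1.4]{TW}. Consider a set with two crystal structures that share a weight function. Assume that in both structures $\eps_i$ counts how often the $i$-th raising operator can be applied, and that raising operators move every element to one common element of weight zero. Put $\kappa_i=\eps_i+\eps_i^*+\langle\wt,\alpha_i\rangle$, and assume the following for every element $b$.
\begin{enumerate}[(K-1)]
\item $\tf_ib$ and $\tf_i^*b$ are non-zero, and $\tf_i\tf_j^*b=\tf_j^*\tf_ib$ for $i\neq j$.
\item $\kappa_i(b)\geq0$, and $\kappa_i(b)=0$ implies $\tf_ib=\tf_i^*b$.
\item $\kappa_i(b)\geq1$ implies $\eps_i^*(\tf_ib)=\eps_i^*(b)$ and $\eps_i(\tf_i^*b)=\eps_i(b)$.
\item $\kappa_i(b)\geq2$ implies $\tf_i\tf_i^*b=\tf_i^*\tf_ib$.
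\end{enumerate}
Then both crystals are isomorphic to $B(\infty)$, and Kashiwara's involution exchanges them.

\begin{theorem}[Crystal]\label{thm:crystal}
The crystal $\fB$ is isomorphic to the crystal $B(\infty)$ of $\cg$, and Kashiwara's involution exchanges its two structures. In particular $|\fB(\mu)|=\dim U(\cn)_\mu$.
\end{theorem}
\begin{proof}
Proposition \ref{prop:strings}, Corollary \ref{cor:head} and Lemma \ref{lem:two} give the standing assumptions and (K-1). By \eqref{eq:weight} and Lemma \ref{lem:one}(a) we have $\kappa_i=\max(n-k,0)$.

If $k\geq n$, then raising $k$ by one raises $\eps_i+\eps_i^*$ by two. So $\tf_iC$ and $\tf_i^*C$ have the same $C_0$, $k$ and $\eps_i$, and they coincide by Lemma \ref{lem:one}(b). This is (K-2). If $k<n$, the sum rises by only one, which is (K-3). If $k\leq n-2$, then (K-3) applies twice. Both composites in (K-4) then have invariants $(C_0,k+2,\eps_i(C)+1)$, so they agree.

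The last assertion is the character formula for $B(\infty)$, see \cite{Kas91}, \cite{Lus}.
\end{proof}

\addtocontents{toc}{\protect\medskip}
\addcontentsline{toc}{section}{Part II: Central fibers and the dual group}
\section{Based maps and central fibers}

\subsection{Spaces of based maps}
Let $e\in\cX$ be the base point of the big cell. The function $\Delta_i$ is a section of a line bundle on $\cX$. Let $Z^\mu$ be the scheme of maps $\gamma\colon\PP^1\to\cX$ with $\gamma(\infty)=e$ such that the divisor $D_i(\gamma)$ of $\gamma^*\Delta_i$ has degree $\mu_i$ for all $i$. These divisors define $\pi\colon Z^\mu\to\A^\mu$. We give $F^\mu=\pi^{-1}(\mu\cdot0)$ the reduced structure.

We recall two facts from \cite[\S2 and Appendix]{BFG}, valid for every symmetrizable $\fg$.
\begin{enumerate}[(Z-1)]
\item $Z^\mu$ is a smooth scheme of finite type and of dimension $2|\mu|$.
\item\label{Z2} (Factorization.) Over the locus in $\A^\mu\times\A^\nu$ of pairs of divisors with disjoint supports, the base change of $Z^{\mu+\nu}$ is canonically isomorphic to $Z^\mu\times Z^\nu$. At each point of these divisors, the isomorphism preserves the germ of the map up to the action of $N^-(\cO)$.
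\end{enumerate}
Together with translations of $\A^1$, factorization identifies every fiber of $\pi$ with a product of central fibers.

\subsection{From maps to arcs}
We take $t$ as the coordinate on $\A^1$, so that each map has a germ at $0$ in $\cX(\cO)$. Let $\cC^{=}_\mu$ be the reduced scheme of arcs in $\cX$ along which each $\Delta_i$ has order exactly $\mu_i$.

\begin{lemma}[Local model]\label{lem:local}
The action map $N^-(\cO)\times F^\mu\to\cC^{=}_\mu$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $\gamma$ be a point of $\cC_\mu^{=}$ with values in a ring $R$. Each $\Delta_i$ is a power of $t$ times a unit along $\gamma$. So on the punctured disc $\gamma=ue$ for a unique $u\in N^-(R((t)))$. By induction along the central series of $N^-$, there is a unique factorization $u=u_+u_-$ with $u_+\in N^-(R[[t]])$, $u_-\in N^-(R[t^{-1}])$ and $u_-(\infty)=1$.

The map $u_-e$ from $\PP^1\setminus\{0\}$ to the big cell agrees on the punctured disc with the arc $u_+^{-1}\gamma$. The two glue to a based map, which lies in $F^\mu$. This construction is inverse to the action map.
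\end{proof}

\begin{remark}
The lemma describes $F^\mu$ as the set of cosets $N^-(\cO)u$ for which $u$ lies in $\GG(\cO)N(\C((t)))t^{-\mu}$. For finite-dimensional $\fg$ this is the intersection of an attracting and a repelling set in the affine Grassmannian.
\end{remark}

Since $Z^\nu$ has finite type, all its maps land in one open set $\cX'$ as in \ref{G4}. Let $X$ be the smooth quotient of $\cX'$, and let $U$ be the unipotent quotient of $N^-$ acting on it. The image of the big cell is a free open $U$-orbit.

\begin{lemma}[Smoothness]\label{lem:smooth}
For every $r\geq1$ the following map is smooth:
$$U(\cO/t^r)\times Z^\nu\to X(\cO/t^r),\qquad(u,\gamma)\mapsto u\gamma\bmod t^r.$$
\end{lemma}
\begin{proof}
The sheaf $\cO_{\PP^1}(-\infty)$ has no cohomology. So a based map to $X$ lifts uniquely along the pro-unipotent torsor $\cX'\to X$, also in families. Thus the tangent space of $Z^\nu$ at $\gamma$ is $H^0(\gamma^*TX(-\infty))$. With $\fu=\operatorname{Lie}U$, the action gives an exact sequence
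$$0\to\fu\otimes\cO_{\PP^1}\to\gamma^*TX\to\cQ\to0,$$
where $\cQ$ is a torsion sheaf supported in $\A^1$. Twisting by $-\infty$ shows that $H^0(\gamma^*TX(-\infty))\cong H^0(\cQ)$.

The differential at $(1,\gamma)$ takes values in $\gamma^*TX\otimes\cO/t^r$. The cokernel of its first component is $\cQ\otimes\cO/t^r$, and $H^0(\cQ)$ surjects onto this. So the differential is surjective. By equivariance it is surjective everywhere.
\end{proof}

Let $Y\subset\cJ$ be closed, stable under $N^-(\cO)\times B(\cO)$, and defined by conditions modulo $t^r$. Over $\cX'$ it comes from a $U(\cO/t^r)$-stable subset of $X(\cO/t^r)$ of the same codimension. Write $\ev^{-1}(Y)\subset Z^\nu$ for the locus of maps whose germ lifts to $Y$. By Lemma \ref{lem:smooth}, the operation $\ev^{-1}$ is a smooth pullback. It preserves codimension and reducedness, and it commutes with taking divisors. This applies to $\cC_\mu$ and its components.

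\begin{theorem}[Flatness]\label{thm:flat}
The variety $F^\mu$ has pure dimension $|\mu|$, and $\pi$ is flat. The map $C\mapsto\ev^{-1}(C)$ is a bijection $\fB(\mu)\to\Irr F^\mu$.
\end{theorem}
\begin{proof}
Since $D_i(\gamma)$ has degree $\mu_i$, we have $F^\mu=\ev^{-1}(\cC_\mu)$ inside $Z^\mu$. By Theorem \ref{thm:codim} it has pure codimension $|\mu|$. By factorization all fibers of $\pi$ have pure dimension $|\mu|$. As $Z^\mu$ and $\A^\mu$ are smooth, $\pi$ is flat.

By Theorem \ref{thm:codim} the preimage of $\cC^{=}_\mu$ is dense in $\cC_\mu$. The groups $B(\cO)$ and $N^-(\cO)$ are connected, so Lemma \ref{lem:local} gives the bijection.
\end{proof}

From now on we identify $\fB(\mu)$ with $\Irr F^\mu$. On the big cell, $m^{(i)}_{21}/m^{(i)}_{11}$ is the coordinate of $N^-$ for the root $-\alpha_i$. So $\eps_i(K)$ is the order of the pole at $0$ of this coordinate along a general map in $K$.

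\section{The specialization algebra}

\subsection{Products of cycles}
Let $V_\mu=H^{BM}_{2|\mu|}(F^\mu,\C)$ and $V=\bigoplus_\mu V_\mu$. The classes $[K]$ for $K\in\fB$ form a basis.

\begin{definition}
Let $K\in\Irr F^\mu$ and $K'\in\Irr F^\nu$. Pull back $Z^{\mu+\nu}$ along the map $\A^1\to\A^{\mu+\nu}$, $z\mapsto\mu\cdot0+\nu\cdot z$. By factorization and translation, this family is $F^\mu\times F^\nu\times\Gm$ over $\Gm$. We define $[K][K']\in V_{\mu+\nu}$ as the divisor of the function $z$ on the closure of $K\times K'\times\Gm$.
\end{definition}

By Theorem \ref{thm:flat} this divisor is a combination of components of $F^{\mu+\nu}$ with non-negative integer coefficients. The product is specialization in Borel--Moore homology. Its transpose is cospecialization in cohomology with compact support, compare \cite{ES}.

\begin{proposition}\label{prop:algebra}
The product is commutative and associative, with unit $[F^0]$. For each $i$, the classes with $\eps_i=0$ span a subalgebra $V^{(i)}$, and the classes with $\eps_i^*=0$ span a subalgebra $V^{(i)*}$.
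\end{proposition}
\begin{proof}
Take components $K_1,K_2,K_3$ of total weight $\mu$, and place them at points $z_1,z_2,z_3$. Let $W$ be the closure of the resulting family in $Z^\mu\times_{\A^\mu}\A^3$. Let $w\in V_\mu$ be the Gysin pullback of $[W]$ to the origin of $\A^3$. It can be computed by intersecting successively with the zero sets of any three linear coordinates \cite[Chapters 2 and 6]{Ful}.

All fibers of $W\to\A^3$ have dimension at most $|\mu|$. So these intersections are proper, and at each stage every component dominates the corresponding linear subspace. Each stage can therefore be computed on the open set where factorization applies. The coordinates $z_2-z_1$, $z_3-z_1$, $z_1$ give $w=([K_1][K_2])[K_3]$. The definition of $w$ is symmetric in the three components, so the product is commutative and associative.

The first column of $m^{(i)}$ is a section of a rank two vector bundle on $\cX$. Its vanishing on the subscheme $D_i(\gamma)$ is a closed condition on $\gamma$. This condition is local at each point of the divisor, and it is invariant under $N^-(\cO)$. A component of a central fiber satisfies it exactly when $\eps_i=0$. If $K$ and $K'$ satisfy it, then by \ref{Z2} so does $K\times K'\times\Gm$, and hence so does the special fiber of its closure. The same argument for the first row treats $\eps_i^*$.
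\end{proof}

\subsection{Multiplication by a simple class}
The variety $F^{\ca_i}$ has a single component $K_i=\tf_i\cJ$. Put $\chi_i=[K_i]$.

\begin{proposition}[Product formula]\label{prop:product}
For $K\in\fB$ we have
$$\chi_i[K]\in[\tf_iK]+\operatorname{span}\{[K']\mid\eps_i(K')\leq\eps_i(K)\}.$$
The same holds with $\tf_i^*$ and $\eps_i^*$.
\end{proposition}
\begin{proof}
Let $K$ correspond to $C\in\fB(\mu)$. Inside $Z^{\mu+\ca_i}$, the locus $\ev^{-1}(\cC_\mu)$ consists of the maps with divisor $\mu\cdot0+\ca_i\cdot z$ for some $z$. Its subscheme $\ev^{-1}(C)$ is reduced of pure dimension $|\mu|+2$. Over $z\neq0$ it equals $K\times K_i\times\Gm$. It has no component over $z=0$, since $\dim F^{\mu+\ca_i}=|\mu|+1$. So it is the closure that defines $[K]\chi_i$.

Let $\phi$ be the coefficient of $t^{\mu_i}$ in $\Delta_i$, regarded as a function on $C$. As $D_i(\gamma)$ has equation $t^{\mu_i}(t-z)$, the divisor of $\phi$ pulls back to the divisor of $z$. Hence $\chi_i[K]$ corresponds to the divisor of $\phi$ on $C$.

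Write $C=D[a]$, and let $c=\mu_i-a$. The first column of $m$ is divisible by $t^c$ on $C$. So every component $C'$ of the divisor has $\eps_i(C')\leq a+1$, with equality exactly when $C'$ meets $D^\circ$. Now $C\cap D^\circ\cong t^a\cO\times D^0$, and there $\phi$ is a unit times the coefficient of $t^a$ in $x$. Thus $D[a+1]$ is the only such component, and it has multiplicity one. The right-hand version is proved in the same way.
\end{proof}

By Proposition \ref{prop:product} and induction, the elements $\chi_i^k[K]$ with $\eps_i(K)=0$ and $k\geq0$ are related to the basis of components by a unitriangular matrix. This proves the following.

\begin{corollary}\label{cor:poly}
The algebra $V$ is the polynomial ring $V^{(i)}[\chi_i]$. The class $[K]$ has degree $a=\eps_i(K)$ in $\chi_i$, with leading coefficient $[\te_i^aK]$. The polynomials of degree at most $a$ are spanned by the classes with $\eps_i\leq a$. Likewise $V=V^{(i)*}[\chi_i]$, with the corresponding statements for $\eps_i^*$.
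\end{corollary}

\section{The specialization algebra: Explicit description}

\subsection{Derivations}
Let $E_i$ be the derivation $\partial/\partial\chi_i$ of $V^{(i)}[\chi_i]$, and let $E_i^*$ be the derivation $\partial/\partial\chi_i$ of $V^{(i)*}[\chi_i]$. Both lower the grading by $\ca_i$. Corollary \ref{cor:poly} gives
\begin{equation}\label{eq:perfect}
E_i[K]\in\eps_i(K)[\te_iK]+\operatorname{span}\{[K']\mid\eps_i(K')<\eps_i(K)-1\},
\end{equation}
and similarly for $E_i^*$. By Corollary \ref{cor:head},
\begin{equation}\label{eq:socle}
\textstyle\bigcap_i\ker E_i=\bigcap_i\ker E_i^*=V_0=\C.
\end{equation}

\begin{lemma}[Left and right commute]\label{lem:commute}
We have $[E_i,E_j^*]=0$ for all $i,j\in I$.
\end{lemma}
\begin{proof}
The commutator $\delta$ is a derivation that lowers the grading by $\ca_i+\ca_j$. In particular it kills every $\chi_p$. Since $V=V^{(j)*}[\chi_j]$, it suffices to show $\delta[K]=0$ when $\eps_j^*(K)=0$. We use induction on $a=\eps_i(K)$.

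Put $K_0=\te_i^aK$. Then $\eps_i(K_0)=0$, and $\eps_j^*(K_0)=0$ by Lemma \ref{lem:two} or Lemma \ref{lem:one}(c). So $\delta[K_0]=0$, which settles the case $a=0$. Let $a>0$. By Corollary \ref{cor:poly} and the induction hypothesis, $\delta$ kills each element of $V^{(j)*}$ whose degree in $\chi_i$ over $V^{(i)}$ is less than $a$.

\emph{Case $i\neq j$.} Here $\chi_i\in V^{(j)*}$. So $[K]-\chi_i^a[K_0]$ lies in $V^{(j)*}$ and has degree less than $a$. It follows that $\delta[K]=0$.

\emph{Case $i=j$.} By Lemma \ref{lem:one}(c) we have $n\geq a>0$. By \eqref{eq:det} there is therefore some $p\neq i$ with $a_{pi}<0$. Put $b=[\tf_iK_p]$. For the component $\tf_iK_p$ we have $k=1$ and $n=-a_{pi}\geq1$, so Lemma \ref{lem:one}(a) gives $b\in V^{(i)*}$. Moreover $b$ has degree one in $\chi_i$, with leading coefficient $\chi_p$, and $\chi_p$ lies in $V^{(i)}\cap V^{(i)*}$. Hence
$$\chi_p^a[K]-b^a[K_0]$$
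lies in $V^{(i)*}$ and has degree less than $a$. It is therefore killed by $\delta$. We also have $\delta b=0$, because $\ca_p-\ca_i\notin Q_+$. This leaves $\chi_p^a\,\delta[K]=0$. By Corollary \ref{cor:poly}, $\chi_p$ is not a zero divisor, so $\delta[K]=0$.
\end{proof}

\begin{lemma}[Serre relations]\label{lem:serre}
For $i\neq j$ we have $(\ad E_i)^{1-a_{ji}}E_j=0$.
\end{lemma}
\begin{proof}
Put $n=-a_{ji}$. The operator $S=(\ad E_i)^{n+1}E_j$ is a derivation that lowers the grading by $\sigma=\ca_j+(n+1)\ca_i$. We show $Sv=0$ for $v\in V_\mu$ by induction on $|\mu|$.

By Lemma \ref{lem:commute} and induction, $E_p^*Sv=SE_p^*v=0$ for all $p$. So $Sv\in V_0$ by \eqref{eq:socle}, and we may assume $\mu=\sigma$.

By \eqref{eq:det}, $\det m^{(i)}$ has generic order $n$ on every component in $\fB(\sigma)$. The first column of $m^{(i)}$ is therefore not divisible by $t^{n+1}$. So no such component has $\eps_i=0$. Corollary \ref{cor:poly} now gives $v=\chi_iv'$ for some $v'$. The derivation $S$ kills both factors for degree reasons.
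\end{proof}

\subsection{The Mirkovi\'c--Vilonen basis}
By Lemma \ref{lem:serre}, the assignment $e_i\mapsto E_i$ defines an action of $\cn$ on $V$ by derivations. Write $v_0\in\C$ for the degree zero part of $v\in V$.

\begin{theorem}[Specialization algebra]\label{thm:main}
The map
$$\Phi\colon V\to\C[\cN],\qquad\Phi(v)(u)=(u\cdot v)_0\quad\text{for }u\in U(\cn),$$
is an isomorphism of graded algebras. It satisfies
$$\Phi(E_iv)(u)=\Phi(v)(ue_i)\qquad\text{and}\qquad\Phi(E_i^*v)(u)=\Phi(v)(e_iu).$$
The elements $\Phi[K]$ for $K\in\fB$ form a biperfect basis in the sense of \cite{BKK}: the basis contains $1$ and satisfies \eqref{eq:perfect} for both families of derivations.
\end{theorem}
\begin{proof}
The map $\Phi$ is multiplicative because $\cn$ acts by derivations and $v\mapsto v_0$ is a homomorphism. By \eqref{eq:socle}, a non-zero homogeneous element can be moved to a non-zero element of $V_0$ by successive operators $E_i$. So $\Phi$ is injective. By Theorem \ref{thm:crystal}, $\dim V_\mu=\dim U(\cn)_\mu$, so $\Phi$ is bijective.

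The first formula is the definition of $\Phi$. For the second, note that $E_i$ and $E_i^*$ agree on $V_{\ca_i}$. Lemma \ref{lem:commute} then gives
$$(u\cdot E_i^*v)_0=(E_i^*(u\cdot v))_0=(e_iu\cdot v)_0.$$
The last statement follows from \eqref{eq:perfect} and its analogue for $E_i^*$.
\end{proof}

Taking graded duals gives the isomorphism $\bigoplus_\mu H_c^{2|\mu|}(F^\mu,\C)\cong U(\cn)$ stated in the introduction.

\subsection{Integrable modules}
Let $\lambda$ be a dominant integral weight of $\cg$, and put $\lambda_i=\langle\lambda,\alpha_i\rangle$. Let $F_\lambda^\mu\subset F^\mu$ be the closed subvariety of maps along which $m^{(i)}_{21}/m^{(i)}_{11}$ has a pole of order at most $\lambda_i$ at $0$, for every $i$.

\begin{corollary}[Modules and multiplicities]\label{cor:modules}
There is an isomorphism
$$\textstyle\bigoplus_\mu H^{BM}_{2|\mu|}(F^\mu_\lambda,\C)\cong L(\lambda).$$
It sends the summand for $\mu$ to the weight space $L(\lambda)_{\lambda-\mu}$, and $E_i^*$ to the action of $e_i$. For a second dominant integral weight $\lambda'$, the multiplicity of $L(\lambda+\lambda'-\mu)$ in $L(\lambda)\otimes L(\lambda')$ is the number of $K\in\Irr F^\mu$ with $\eps_i(K)\leq\lambda_i$ and $\eps_i^*(K)\leq\lambda'_i$ for all $i$.
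\end{corollary}
\begin{proof}
The left-hand side is spanned by the classes with $\eps_i\leq\lambda_i$ for all $i$. By Corollary \ref{cor:poly} it equals $\bigcap_i\ker E_i^{\lambda_i+1}$. The map $\Phi$ identifies this with the graded dual of
$$M_\lambda=U(\cn)\big/\textstyle\sum_iU(\cn)e_i^{\lambda_i+1}.$$
By \cite[Corollary 10.4]{Kac}, $M_\lambda$ is the simple module of lowest weight $-\lambda$. Its graded dual is $L(\lambda)$, with $e_i$ acting as $-E_i^*$. Rescaling degree $\mu$ by $(-1)^{|\mu|}$ removes the sign.

The tensor product is completely reducible. Its highest weight vectors of weight $\lambda+\lambda'-\mu$ correspond to $\cn$-linear maps $M_{\lambda'}\to L(\lambda)$ that send the generator into $L(\lambda)_{\lambda-\mu}$. These correspond in turn to the vectors in $L(\lambda)_{\lambda-\mu}$ killed by all $e_i^{\lambda_i'+1}$. Applying Corollary \ref{cor:poly} to $E_i^*$ gives the count.
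\end{proof}

\appendix
\section{Example in rank two}
Let $I=\{i,j\}$, and assume $n=-a_{ji}\geq1$.

\subsection{Components}
We list the components of weight $\ca_j+k\ca_i$. If such a component $C$ has $\eps_i=\eps_i^*=0$, then $\eps_j(C)=1$. By Lemma \ref{lem:two}, all starred invariants of $\te_jC$ vanish, so $k=0$. Hence in general $C_0=K_j$, and by Lemma \ref{lem:one} the components are
$$\tf_i^{\,k-l}(\tf_i^*)^lK_j,\qquad0\leq l\leq\min(k,n).$$
There are $k+1$ of them for $k\leq n$, one for each word in $e_i$ and $e_j$ of this weight. For $k=n+1$ there is one fewer than the number of words. The missing component accounts for the Serre relation.

\subsection{Products}
For $k=1$ the two components are $\tf_iK_j$ and $\tf_jK_i$. Applying Proposition \ref{prop:product} to $i$ and to $j$ gives
$$\chi_i\chi_j=[\tf_iK_j]+[\tf_jK_i].$$
Under $\Phi$, the two summands form the basis dual to $e_je_i$ and $e_ie_j$.

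For the hyperbolic matrix $\left(\begin{smallmatrix}2&-3\\-3&2\end{smallmatrix}\right)$, the Serre relations have total degree five. Thus $F^{2\ca_i+2\ca_j}$ is a fourfold with $\binom42=6$ irreducible components.

\begin{thebibliography}{FFKM}
\bibitem[BKK]{BKK} P.~Baumann, J.~Kamnitzer, A.~Knutson, \emph{The Mirkovi\'c--Vilonen basis and Duistermaat--Heckman measures}, Acta Math. 227 (2021).
\bibitem[BNS]{BNS} A.~Bouthier, B.~C.~Ng\^o, Y.~Sakellaridis, \emph{On the formal arc space of a reductive monoid}, Amer. J. Math. 138 (2016).
\bibitem[BV]{BV} A.~Bouthier, E.~Vasserot, \emph{On the geometric Satake equivalence for Kac--Moody groups}, preprint (2025).
\bibitem[BFG]{BFG} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, in: The unity of mathematics, Progr. Math. 244 (2006); arXiv:math/0301176.
\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019).
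\bibitem[BG]{BG} A.~Braverman, D.~Gaitsgory, \emph{Crystals via the affine Grassmannian}, Duke Math. J. 107 (2001).
\bibitem[ES]{ES} J.~N.~Eberhardt, C.~Stroppel, \emph{Standard extension algebras I: Perverse sheaves and Fukaya calculus}, arXiv preprint (2023).
\bibitem[ELM]{ELM} L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004).
\bibitem[FFKM]{FFKM} B.~Feigin, M.~Finkelberg, A.~Kuznetsov, I.~Mirkovi\'c, \emph{Semi-infinite flags II. Local and global intersection cohomology of quasimaps' spaces}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).
\bibitem[FKM]{FKM} M.~Finkelberg, V.~Krylov, I.~Mirkovi\'c, \emph{Drinfeld--Gaitsgory--Vinberg interpolation Grassmannian and geometric Satake equivalence}, J. Topol. 13 (2020).
\bibitem[FZ]{FZ} S.~Fomin, A.~Zelevinsky, \emph{Double Bruhat cells and total positivity}, J. Amer. Math. Soc. 12 (1999).
\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.
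\bibitem[GR]{GR} S.~Gaussent, G.~Rousseau, \emph{Kac--Moody groups, hovels and Littelmann paths}, Ann. Inst. Fourier 58 (2008).
\bibitem[H\'eb]{Heb} A.~H\'ebert, \emph{Gindikin--Karpelevich finiteness for Kac--Moody groups over local fields}, Int. Math. Res. Not. (2017).
\bibitem[Kac]{Kac} V.~Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.
\bibitem[Ka89]{Kas} M.~Kashiwara, \emph{The flag manifold of Kac--Moody Lie algebra}, in: Algebraic analysis, geometry, and number theory, Johns Hopkins University Press, 1989.
\bibitem[Ka91]{Kas91} M.~Kashiwara, \emph{On crystal bases of the $q$-analogue of universal enveloping algebras}, Duke Math. J. 63 (1991).
\bibitem[KSa]{KSa} M.~Kashiwara, Y.~Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. 89 (1997).
\bibitem[KSh]{KSh} M.~Kashiwara, M.~Shimozono, \emph{Equivariant $K$-theory of affine flag manifolds and affine Grothendieck polynomials}, Duke Math. J. 148 (2009).
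\bibitem[KuS]{KuS} S.~Kumar, K.~Schwede, \emph{Richardson varieties have Kawamata log terminal singularities}, Int. Math. Res. Not. (2014).
\bibitem[Lus]{Lus} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem[Mut]{Mut} D.~Muthiah, \emph{Double MV cycles and the Naito--Sagaki--Saito crystal}, Adv. Math. 240 (2013).
\bibitem[Nak]{Nak} H.~Nakajima, \emph{Towards geometric Satake correspondence for Kac--Moody algebras, Cherkis bow varieties and affine Lie algebras of type $A$}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
\bibitem[Sch]{Sch} S.~Schieder, \emph{Monodromy and Vinberg fusion for the principal degeneration of the space of $G$-bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[TW]{TW} P.~Tingley, B.~Webster, \emph{Mirkovi\'c--Vilonen polytopes and Khovanov--Lauda--Rouquier algebras}, Compos. Math. 152 (2016).
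\end{thebibliography}

\end{document}
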